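\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\vc}{\operatorname{vc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}}

\title{Sparsifying with Containers:\\
Massively Parallel Matching and Vertex Cover\\
in $\tO(\log^{1/3}\Delta)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ghaffari and Uitto [SODA'19] approximate maximum matching and minimum vertex cover in $\tO(\sqrt{\log\Delta})$ rounds of Massively Parallel Computation (MPC) with memory $n^\alpha$ per machine. Here $n$, $m$ and $\Delta$ are the number of vertices, the number of edges and the maximum degree. On general graphs, the exponent $1/2$ has remained the best known for every constant approximation factor. We lower it. For all constants $\alpha,\eps\in(0,1)$, we compute a $(1+\eps)$-approximate maximum matching and a $(2+\eps)$-approximate minimum vertex cover within either of the following bounds.
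\begin{itemize}
\item \textbf{Almost Linear Total Memory:} $\tO(\log^{1/3}\Delta)$ rounds with total memory $\tO(m)+n^{1+o(1)}$.
\item \textbf{Near-Linear Total Memory:} $\tO(\log^{2/5}n)$ rounds with total memory $\tO(m+n)$.
\end{itemize}
The local computations respect the memory bound, but they do not run in polynomial time.
\end{abstract}

\section{Introduction and Related Work}
We give a fast parallel method for finding a sparse subgraph that retains a constant fraction of the maximum matching. Known algorithms are faster on sparse graphs, and running them on this subgraph improves the round complexity on all graphs.

\subsection{Massively Parallel Computation (MPC)}

\paragraph{The MPC model:} The edges of the input graph are spread over machines, which communicate in synchronous rounds~\cite{KSV10}. In the \emph{strongly sublinear} regime, a machine stores, sends and receives $O(n^\alpha)$ words per round, for an arbitrary constant $\alpha\in(0,1)$. Only rounds are counted, and local running time is unrestricted. In round complexities, $\tO(\cdot)$ hides $\poly(\log\log n)$ factors. In memory bounds, it hides $\poly(\log n)$ factors.

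\paragraph{State of the Art:} With $\tO(n)$ memory per machine, approximate and even maximal matchings can be found in $\poly(\log\log n)$ rounds~\cite{CLM18,BHH19}. In the strongly sublinear regime, Ghaffari and Uitto~\cite{GU19} solve maximal independent set (MIS), maximal matching, $(1+\eps)$-approximate matching and $2$-approximate vertex cover in $O(\sqrt{\log\Delta}\log\log\Delta+\sqrt{\log\log n})$ rounds, with total memory $\tO(m+n)$. Onak~\cite{Ona18} also obtained $\tO(\sqrt{\log n})$ rounds. These bounds are still reported as the best known for general graphs~\cite{ABGS25,GG25,LLU26}. On the other side, there is a conditional $\Omega(\log\log n)$ lower bound for component-stable algorithms~\cite{GKU19,CDP21}.

\paragraph{The Square-Root Barrier:} The known algorithms sample the edges needed for $j$ rounds of a distributed algorithm and then collect neighborhoods of size $2^{O(j^2)}$. This limits $j$ to $O(\sqrt{\log n})$. Azarmehr, Behnezhad, Ghafari and Sudan~\cite{ABGS25} showed that substantially better non-adaptive local algorithms, which would speed up this scheme, do not exist. The barrier was recently passed for orientation and other problems solved by peeling with a fixed threshold, by Ghaffari and Grunau~\cite{GG25} and by Mitrovi\'c, Pan and Sheu~\cite{MPS26}. The latter paper leaves open whether comparable progress is possible for the peeling process behind constant-approximate matching.

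\paragraph{Our Result:} We pass the barrier for both approximation problems.

\begin{theorem}\label{thm:main}
Let $\alpha,\eps\in(0,1)$ be constants. There are MPC algorithms with memory $O(n^\alpha)$ per machine that, with probability at least $1-n^{-10}$, compute a $(1+\eps)$-approximate maximum matching and a $(2+\eps)$-approximate minimum vertex cover of any graph with $n$ vertices, $m$ edges and maximum degree at most $\Delta$, where $2\le\Delta\le n$,
\begin{enumerate}
\item[(a)] in $\tO(\log^{1/3}\Delta)$ rounds with total memory $\tO(m+n^{1+1/\log\log n})$, and
\item[(b)] in $\tO(\log^{2/5}n)$ rounds with total memory $\tO(m+n)$.
\end{enumerate}
\end{theorem}

Neither exponent depends on $\alpha$, and part (b) has the same memory bounds as~\cite{GU19}. The theorem has three limitations. It does not reach $\poly(\log\log n)$ rounds, which remains the natural goal. It does not improve the bounds for MIS, for maximal matching, or for the exact factor $2$ in vertex cover. Finally, the machines perform exhaustive searches, which take space $n^{o(1)}$ but time $2^{n^{o(1)}}$, whereas the local computations in~\cite{GU19} take polynomial time.

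\subsection{The Method and Its Sources}
We cut the graph into overlapping pieces whose adjacency matrices are close to low rank. One machine can then survey the nearly independent sets of a piece, even if the piece is far too large to store. It replaces these sets by a small family of \emph{containers}. A few random vertices suffice to choose among the containers, so the pieces interact through a sparse graph and many steps can be simulated at once.

Several ingredients have well-known ancestors. The dichotomy between low threshold rank and small non-expanding sets is due to Arora, Barak and Steurer~\cite{ABS15}, and its relation to $2\to q$ norms to Barak et al.~\cite{BBH12}. Trading the size of clusters against their overlap is the idea behind sparse covers~\cite{AP90}. Davies-Peck~\cite{Dav26} uses clusterings to speed up matching in the $\mathsf{LOCAL}$ model. Containers for independent sets go back to Kleitman and Winston~\cite{KW82}. We build ours by removing global correlations at a small cost in entropy, as in~\cite{BRS11,Eld20}. We also use filtering by edge sampling~\cite{LMSV11}, the local ratio argument~\cite{BE85}, and randomized range finding~\cite{HMT11}. Our last step is a call to~\cite{GU19}.

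\subsection*{Roadmap}
Section~\ref{sec:warm} describes the basic process that we accelerate. Section~\ref{sec:sparse} proves the sparsification theorem, and Section~\ref{sec:impl} derives Theorem~\ref{thm:main} from it. One rounding lemma is proved in Appendix~\ref{app}.

\section{Warm Up: Covering Edges by Weightings}\label{sec:warm}

\paragraph{Conventions.} Logarithms are in base $2$, and $n$ is sufficiently large. We write $\mu(\cdot)$ and $\vc(\cdot)$ for the sizes of a maximum matching and a minimum vertex cover, and $f(X)$ for $\sum_{v\in X}f(v)$. With high probability (w.h.p.) means with probability $1-n^{-c}$, for a constant $c$ as large as we like. Sorting and prefix sums take $O(1)$ rounds~\cite{GSZ11}, and hence so do aggregation, broadcast and sampling. We also use \emph{graph exponentiation}~\cite{LW10,GU19}. In a digraph of out-degree $D\ge2$ whose nodes hold records of size $L$, it lets every node collect all records within $j$ hops in $O(1+\log j)$ rounds, with memory $LD^{O(j)}$ per node.

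Throughout, we grow a set $C$ of vertices, which will be the cover, and a set $F$ of edges, which will be the sparse subgraph.

\paragraph{Weightings.} A \emph{weighting} is a function $y:V\to\{0\}\cup\{4^j:j\in\mathbb{Z}\}$. Its weight is $|y|=y(V)$. It \emph{covers} an edge $uv$ if $y(u)y(v)\ge1$. The at most $|y|$ vertices with $y(v)\ge1$ touch every edge that $y$ covers. A weighting with $|y|<1$ covers nothing, and we drop such weightings. A vertex that joins $C$ gets weight $0$ in all weightings.

To \emph{shift} $y$ along a set $X$ is to divide it by $4$ on $X$ and multiply it by $4$ elsewhere. Every covered edge that is not inside $X$ stays covered. If $y(X)\ge0.95|y|$, the shift at least halves $|y|$.

\paragraph{Peeling.} Every vertex has a \emph{charge}, initially $0$. A \emph{peeling step} adds $c(v)\in[0,1]$ to the charge of each vertex $v$, where $c$ vanishes on $C$. It then puts the vertices of charge at least $1$ into $C$. The step is \emph{legal} if $c(Z)\ge c(V)/250$ for every vertex cover $Z$ of the current $F$.

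\begin{lemma}\label{lem:peel}
(A) Legal peeling steps put at most $500\vc(F)$ vertices into $C$ altogether, where $F$ is the final edge set.

(B) Let $w\ge0$ vanish on $C$, and suppose $w(Z)\ge0.02\,w(V)>0$ for every vertex cover $Z$ of $F$. Let $0.99w\le\hat w\le1.01w$. Let $\tau$ be the largest power of two with $\hat w(\{\hat w\ge\tau\})\ge0.01\,w(V)$. Then the step $c=\min\{1,\hat w/\tau\}$ is legal, and it removes vertices of total $w$-value at least $0.009\,w(V)$.
\end{lemma}
\begin{proof}
(A) A minimum vertex cover $Z$ of the final $F$ covers every earlier $F$. No charge exceeds $2$, so the total charge of $V$ is at most $250\cdot2|Z|$.

(B) All of $\{\hat w\ge\tau\}$ is removed, and $c(V)\le1.01\,w(V)/\tau$. Outside $\{\hat w\ge2\tau\}$ we have $c\ge\hat w/(2\tau)$. By the maximality of $\tau$, this gives $c(Z)\ge(0.0198-0.01)\,w(V)/(2\tau)\ge c(V)/250$.
\end{proof}

\paragraph{Basic Process:} Suppose that $F$ is divided into subgraphs, each stored on one machine and covered by its own weighting. Let $w$ be the sum of the weightings. A machine that finds an independent set carrying $95\%$ of its weight can shift along it, which halves the weight and uncovers nothing. If machines holding half of $w(V)$ can do so, then $w(V)$ drops by a constant factor. Otherwise every vertex cover of $F$ carries $2.5\%$ of $w(V)$, and Lemma~\ref{lem:peel}(B) gives such a drop by peeling. So $O(s)$ steps reduce the total weight by a factor $2^s$, however large the degrees are. Once the total weight is negligible, we add to $C$ all vertices that have weight at least $1$ in some weighting.

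\section{The Sparsification Algorithm}\label{sec:sparse}
Let $\ell=\log n$ and $\kappa=\lceil\log\ell\rceil$. The algorithm has an integer time parameter $T$ and a memory parameter $B$. With $\lambda=\ell/B$, we require
\begin{equation}\label{eq:cond}
\kappa\le\lambda,\qquad \kappa^{10}\lambda^2\le T,\qquad \kappa^{10}T^2\le B,
\end{equation}
and we set
\[
s=T^2,\qquad \sigma=\kappa^7s,\qquad b=B/\kappa^2,\qquad r=\lceil T/\kappa^2\rceil,\qquad k=\min\{B/2,\;T^3/\lambda^2\}.
\]

\begin{theorem}\label{thm:sparse}
Assume \eqref{eq:cond}. Consider a graph with $N\le n$ vertices and $m\le N2^{2\kappa k}$ edges. In $\tO(T)$ rounds, with total memory $\tO(m+n+N2^B)$, one can w.h.p.\ compute a set $F$ of at most $N2^{O(\sigma)}$ of its edges and a vertex cover $C$ of the whole graph with $|C|\le500\vc(F)+N2^{-3s}$.
\end{theorem}

\subsection{Overview and Definitions}

\paragraph{Intuitive Discussion.} This paragraph is informal, and it takes $B\approx\ell$. We start from the single weighting $y\equiv1$ and measure a weighting by $|y|^{1+\gamma}$, where $\gamma\approx s/\ell$. This potential has to drop by $2^{O(s)}$, and it rewards cutting a graph into smaller overlapping pieces. After suitable cuts, the rest of a piece has low rank up to an error of about $2^{-s}$. The edges lost in this error are tried again, and about $(\log\Delta)/s$ attempts exhaust them. We shift along containers instead of independent sets. With $2^{2^{O(h)}}$ containers, where $h\approx r/\gamma$, the edges inside a container can be cut off for a $2^{-r}$ fraction of the potential. Choosing a container takes $2^{O(h)}$ samples. So exponentiation simulates $r$ steps if $rh\le\ell$, that is, if $r\approx\sqrt s$. The resulting $(\log\Delta)/s+\sqrt s$ rounds are minimized at $s=\log^{2/3}\Delta$.

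\paragraph{Parameters of a Stage.} The algorithm works in stages. A stage has a parameter $M\in(B/2,\ell]$ and handles weightings with $|y|\le2^M$. It uses
\[
\gamma=s/M,\qquad t=\lceil8\kappa/\gamma\rceil,\qquad d=b/t,\qquad R=\lceil TM/B\rceil,\qquad h=\kappa rt.
\]
Thus $d=\Theta(T^2B/(\kappa^3M))$ and $h=\Theta(M/T)$. Write $x\ll x'$ for $x=O(x'/\kappa)$. Substituting into \eqref{eq:cond} gives the following relations, which we use without further mention:
\begin{gather*}
\kappa\ll r\ll R\ll d\ll s\ll\sigma\ll b\ll M,\qquad r\ll h\ll b,\qquad s\ll k,\qquad \gamma\ll1,\\
d\ll\gamma b,\qquad R/\gamma\ll M,\qquad rh=O(M/\kappa^2),\qquad Rk/d=O(\kappa^3s).
\end{gather*}
We verify in Section~\ref{sec:together} that the following holds at all times:
\begin{equation}\label{eq:inv}
\text{all nonzero weights lie in $[2^{-\sigma},2^{\sigma}]$, and all weightings together weigh at most $N2^{\sigma}$.}
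\end{equation}

\paragraph{Labelled Graphs.} Let $H$ be a multigraph on the support of $y$. Let $\Lambda$ be a power of two with $\deg_H(v)\le\Lambda y(v)$ for all $v$. Put $\pi=y/|y|$. Expectations over vertices, and norms and inner products of functions on vertices, refer to $\pi$. The operator
\[
(Ag)(v)=\frac{1}{\Lambda y(v)}\sum_{uv\in E(H)}g(u)
\]
is self-adjoint and substochastic, so $\|A\|\le1$. The \emph{mass} of an edge set $E'$ is $2|E'|/(\Lambda|y|)\le1$. The edges inside a set $X$ have mass $\ip{1_X}{A1_X}$.

We call $(H,y,\Lambda)$ \emph{labelled} if each vertex has a vector $\phi(v)$ of at most $2^{8b}$ numbers, each with $\poly(\ell)$ binary digits, such that
\begin{equation}\label{eq:label}
\Big|\sum_{(u,v)}f(u)g(v)\Big|\le2^{-d}\Lambda\Big(\sum_vy(v)f(v)^2\Big)^{1/2}\Big(\sum_vy(v)g(v)^2\Big)^{1/2}
\quad\text{whenever }\sum_vf(v)\phi(v)=0.
\end{equation}
The first sum is over both orientations of all edges. Let $\Pi$ be the orthogonal projection onto the span of the coordinates of $\phi/y$. Then \eqref{eq:label} says exactly that $\|(\Id-\Pi)A\|=\|A(\Id-\Pi)\|\le2^{-d}$.

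Labels are inherited. Suppose that $y'$ has support $U\subseteq V(H)$ and $y'\ge4^{-r}y$ on $U$. Extending $f$ and $g$ by zero in \eqref{eq:label} shows that $(H[U],y',4^r\Lambda)$ is labelled by the same vectors.

\subsection{Cutting Off Small Sets and Computing Labels}
We run a diffusion from every vertex and delete the edges that keep it concentrated. The diffusion continues after a deletion instead of restarting, which is why $t$ steps suffice.

\begin{lemma}\label{lem:label}
Let $(H,y,\Lambda)$ satisfy $\deg_H\le\Lambda y\le2^{O(\sigma)}$. In $\tO(M/B)$ rounds, with memory $2^{O(b)}$ per vertex, one can w.h.p.\ compute sets $W_j$ with $\sum_j\pi(W_j)^{1+\gamma}\le4^{-R}$, together with labels for the graph obtained by deleting all edges that lie inside some $W_j$.
\end{lemma}
\begin{proof}
We associate with each vertex $v$ a function $P_v\ge0$ on the vertices, which is never stored in full. Initially $P_v=1_{\{v\}}/\pi(v)$ and $D=2M$. We maintain
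\[
\E_zP_v(z)\le1,\qquad \E_vP_v(z)\le1,\qquad P_v(z)\le2^{2M},\qquad \|P_v\|^2\le2^D .
\]
While $D>b$, we perform the following step. Let $\delta=\gamma D/8$, and let $Q_v=\frac{1}{\Lambda y(v)}\sum_{uv}P_u$, summing over the current edges. Call an edge \emph{correlated} if $\ip{P_u}{Q_v}>2^{D-\delta}$ for one of its orientations $(u,v)$. We find sets such that each correlated edge is inside one of them, and we delete all edges inside these sets. We then replace $P_v$ by $P'_v=\frac{1}{\Lambda y(v)}\sum_{uv}P_u$, summing over the remaining edges, and $D$ by $D-\delta$.

The degree bound preserves the first three invariants. The last holds because $0\le P'_v\le Q_v$, so that $\|P'_v\|^2\le\ip{P'_v}{Q_v}\le2^{D-\delta}$. There are at most $t$ steps, since $2M(1-\gamma/8)^t\le2$.

\paragraph{Finding the sets.} Let $(u,v)$ be correlated and $g=\min\{P_u,Q_v\}$. Since $\ip{P_u}{Q_v}=\ip{g}{\max\{P_u,Q_v\}}$, Cauchy--Schwarz gives $\|g\|^2\ge2^{D-2\delta-1}$. As $\E g\le1$, values below $2^{D-2\delta-2}$ contribute at most half of this bound. Hence one of the $O(\ell)$ powers of two $x\in[2^{D-2\delta-3},2^{2M}]$ satisfies
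\begin{equation}\label{eq:level}
x^2\,\pi(\{g\ge x\})=\Omega(2^{D-2\delta}/\ell).
\end{equation}
For each $x$ in this range, make each vertex $z$ an \emph{$x$-seed} independently with probability $\min\{1,\ell^32^{2\delta-D}x^2\pi(z)\}$. Put $S_v=P_v+Q_v$. For each $x$-seed $z$ we will compute a set with
\begin{equation}\label{eq:sandwich}
\{v:S_v(z)\ge x\}\subseteq W_{z,x}\subseteq\{v:S_v(z)\ge x/2\}.
\end{equation}
By \eqref{eq:level}, w.h.p.\ every correlated edge is inside one of these sets. Since $\|S_v\|^2\le4\cdot2^D$, a Chernoff bound shows that w.h.p., for all $v$ and $x$,
\begin{equation}\label{eq:few}
\sum_{x\text{-seeds }z}\min\{1,S_v(z)^2/x^2\}\le K:=\lceil8\ell^34^\delta\rceil.
\end{equation}
So each vertex lies in $O(\ell K)$ sets. By Markov's inequality, $\pi(W_{z,x})\le4/x\le2^{2\delta+5-D}$. The sets of this step therefore satisfy
\[
\sum\pi(W_{z,x})^{1+\gamma}\le O(\ell^4)\,2^{2\delta-\gamma(D-2\delta-5)}\le2^{-\gamma D/2}\le2^{-\gamma b/2}\le4^{-R}/t .
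\]

To compute the sets we use CountSketch~\cite{CCF04}. This is a random linear map to $O(K'\log n)$ coordinates, specified by $\poly(\ell)$ bits. From the image of a fixed vector, w.h.p.\ every entry can be recovered within $\theta/\sqrt{K'}$, where $\theta$ is the Euclidean norm of the vector without its $K'$ largest entries. We apply it with $K'=16K$ to the restriction of $S_v$ to the $x$-seeds. By \eqref{eq:few}, the error is at most $x/4$. Vertex $v$ joins $W_{z,x}$ if its estimate is at least $3x/4$, which gives \eqref{eq:sandwich}.

We draw independent seeds and maps for all steps and all $x$ at the start. Each vertex knows the sketches of its initial $P_v$. By linearity, it obtains all later sketches from those of its neighbors. The seeds and maps of a step affect no earlier deletion, so they are independent of the functions $P_v$ and $Q_v$ of that step.

\paragraph{Computing the labels.} Let $A$ now be the operator of the final graph, reached after $t_0\le t$ steps. Edges were only deleted, so the kernel of $A^{t_0}$ with respect to $\pi$ is entrywise at most the final $P_v(z)$. Thus $\tr A^{2t}\le\tr A^{2t_0}\le2^b$.

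Let $\omega(v)=\pm\pi(v)^{-1/2}$ with independent random signs, and let $\psi=A^t\omega$. Then $\E[\psi\otimes\psi]=A^{2t}$ and $\E\|\psi\|^4\le3\cdot2^{2b}$. The average of $\psi\otimes\psi$ over $2^{7b}$ independent copies has expected squared Hilbert--Schmidt distance at most $3\cdot2^{-5b}$ from $A^{2t}$. So the distance is at most $2^{-2b}$ with probability at least $1-3\cdot2^{-b}$. In that case, Jensen's inequality shows that every unit $f$ orthogonal to all copies satisfies
\[
\|Af\|^{2t}\le\ip{f}{A^{2t}f}\le2^{-2b},\qquad\text{that is,}\qquad\|Af\|\le2^{-d}.
\]
We take $\lceil\ell\rceil$ such batches, so that w.h.p.\ one of them succeeds. The coordinates of $\phi$ are the functions $|y|^{-1/2}y\psi$. Their values have $\poly(\ell)$ binary digits, because weights are powers of $4$ and $\Lambda$ is a power of $2$.

\paragraph{Round complexity.} We have described an $O(t)$-round message-passing algorithm on $H$, with states of size $2^{O(b)}$. Balls of radius $\lfloor b/\sigma\rfloor$ have size $2^{O(b)}$. So $O(1+t\sigma/b)=\tO(M/B)$ applications of graph exponentiation simulate it.
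\end{proof}

\subsection{Constructing the Containers}
Fix a labelled graph, and let $\beta=2^{-5r}$ and $\rho=\beta^2/32$. The next lemma cuts off edges whose endpoints are much more correlated than a random pair of vertices. Its proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:round}
Let the vertices have Euclidean vectors $f_v$, of dimension $2^{O(b)}$ and length at most $1$, such that $\E_v\ip{f_v}{\xi}^2\le2^{-h}$ for all unit vectors $\xi$. Then there are $2^{O(b)}$ sets $W_j$ with $\sum_j\pi(W_j)^{1+\gamma/2}\le\beta$ and the following properties. The edges $uv$ with $|\ip{f_u}{f_v}|\ge\rho$ that are inside no $W_j$ have mass at most $2^{-d/2}$. A Boolean circuit of size $2^{O(b)}$ decides which sets contain $v$, given $2^{O(b)}$ digits of $f_v$.
\end{lemma}

A \emph{container} is a Boolean circuit of size at most $2^{\kappa b}$ that maps $(\phi(v),y(v))$ to the memberships of $v$ in sets $X,W_1,W_2,\dots$. We refer to it by its main set $X$. Its \emph{cost} is $\sum_j\pi(W_j)^{1+\gamma/2}$. Its \emph{loss} is the mass of the edges that are inside $X$ but inside no $W_j$.

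\begin{lemma}\label{lem:cont}
In $O(1)$ rounds, one machine can collect $2^{O(\kappa b)}$ bits from which it can enumerate, in space $2^{O(\kappa b)}$, a family $\mathcal{C}$ of containers with the following properties w.h.p.
\begin{enumerate}
\item $\log|\mathcal{C}|\le2^{O(h)}$.
\item Each member has cost at most $3\beta$ and loss at most $3\cdot2^{-d/5}$.
\item For every independent set $I$ of $H$, some $X\in\mathcal{C}$ has $\pi(I\setminus X)\le3\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta=2^{-d/4}$, so that $\|(\Id-\Pi)A\|\le\eta^4$.

\paragraph{Independent sets have short descriptions.} For an independent set $I$, let
\[
X_1=\{\Pi A1_I\le\eta^2\},\qquad X_2=\{\Pi A1_{X_1}\le\eta\}.
\]
Since $A1_I$ vanishes on $I$, we have $\pi(I\setminus X_1)\le\eta^4$. Also $\ip{1_I}{A1_{X_1}}=\ip{1_{X_1}}{A1_I}\le\eta^2+\eta^4$. So $\ip{1_I}{|\Pi A1_{X_1}|}\le2\eta^2$, and $\pi(I\setminus X_2)\le2\eta$. Thus $X_1\cap X_2$ contains $I$ up to measure $3\eta$. The edges inside it have mass at most $\ip{1_{X_2}}{A1_{X_1}}\le2\eta$.

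Each $X_i$ is a linear threshold function of the digits of $(\phi(v),y(v))$. Every such function can be realized with integer coefficients of polynomial length~\cite{Mur71}. So $X_1\cap X_2$ has a circuit of size $2^{c_0b}$, for an absolute constant $c_0$. Call a set \emph{basic} if it has a circuit of this size.

\paragraph{Few containers suffice.} Let $\mathcal{J}$ be a nonempty collection of basic sets, each spanning mass at most $4\eta$, and let $\theta=2^{-h-2}$. We claim that some container $X$, of cost at most $\beta$ and loss at most $2^{-d/5}$, satisfies $\pi(I\setminus X)\le\beta$ for at least an $e^{-2/\theta}/4$ fraction of the sets $I\in\mathcal{J}$.

For a distribution $\nu$ on $\mathcal{J}$, let $p=\E_{I\sim\nu}1_I$, and let $\mathrm{Ent}(\nu)$ be its entropy in nats. Choose $\nu$ to maximize $\|p\|^2+\theta\,\mathrm{Ent}(\nu)$. Comparison with the uniform distribution gives
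\begin{equation}\label{eq:ent}
\mathrm{Ent}(\nu)\ge\ln|\mathcal{J}|-1/\theta .
\end{equation}
Let $\zeta$ be the top eigenvalue of the covariance operator of $1_I$, with unit eigenfunction $g$. Let $x_I=\ip{1_I-p}{g}\in[-1,1]$. The two distributions $\nu(I)(1\pm x_I)$ have means $p\pm\zeta g$. Their average entropy is at least $\mathrm{Ent}(\nu)-\zeta$, because $\E_\nu x_I^2=\zeta$ and $(1+x)\ln(1+x)+(1-x)\ln(1-x)\le2x^2$. Maximality gives $\zeta^2-\theta\zeta\le0$, so $\zeta\le\theta$.

Draw $K=\lceil\ell^2/\theta^2\rceil$ sets $I_1,\dots,I_K$ from $\nu$. By Hoeffding's inequality, we can fix them so that, for every vertex and every pair of vertices, the fraction of the sets containing it is within $\theta$ of the probability under $\nu$. Let $\hat p(v)$ be the fraction containing $v$, and put
\[
X=\{\hat p\ge\beta/4\},\qquad f_v=K^{-1/2}\big(1_{I_j}(v)-\hat p(v)\big)_{j\le K}.
\]
The kernel $\ip{f_u}{f_v}$ is entrywise within $3\theta$ of the covariance kernel, so its operator norm is at most $4\theta=2^{-h}$. This norm equals $\max_{\|\xi\|=1}\E_v\ip{f_v}{\xi}^2$. Hence Lemma~\ref{lem:round} supplies sets $W_j$ of cost at most $\beta$. Together with $X$, they are computed by a circuit of size $2^{O(b)}\le2^{\kappa b}$.

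An edge $uv$ inside $X$ has $\hat p(u)\hat p(v)\ge2\rho$. So $\ip{f_u}{f_v}\le-\rho$, unless the edge is inside more than a $\rho$ fraction of the sets $I_j$. Such exceptions have mass at most $4\eta/\rho$. The loss is therefore at most $4\eta/\rho+2^{-d/2}\le2^{-d/5}$.

Outside $X$ we have $p\le\beta/2$. By Markov's inequality, $\mathcal{J}'=\{I:\pi(I\setminus X)\le\beta\}$ has $\nu$-probability at least $1/2$. So $\mathrm{Ent}(\nu)\le\ln2+\frac12\ln|\mathcal{J}'|+\frac12\ln|\mathcal{J}|$, and \eqref{eq:ent} proves the claim. There are $2^{2^{O(b)}}$ circuits of size $2^{c_0b}$. Applying the claim repeatedly to the sets not yet served, we serve all of $\mathcal{J}$ with $e^{2/\theta}2^{O(b)}=2^{2^{O(h)}}$ containers.

\paragraph{Finding them from a sample.} The machine receives $\Lambda$, $|y|$ and $|E(H)|$. It also receives $2^{7\kappa b}$ vertices drawn from $\pi$ and as many uniformly random edges, with their labels and weights. There are at most $2^{2^{2\kappa b}}$ circuits of size $2^{\kappa b}$. So w.h.p.\ the sample estimates, within $2^{-2\kappa b}$, every measure and mass used below. It then also estimates every cost within $2^{1-\kappa b}$.

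The machine considers the following set cover instance. The elements are the circuits of basic sets $I$ whose estimated inner mass is at most $3\eta$. The sets are the containers with estimated cost at most $2\beta$ and estimated loss at most $2\cdot2^{-d/5}$. A container $X$ serves $I$ if the estimate of $\pi(I\setminus X)$ is at most $2\beta$. We have shown that there is a solution of size $2^{2^{O(h)}}$. By the first part of the proof, every solution has properties 2 and 3.

Set cover has a deterministic $\mathsf{NC}$ algorithm with a logarithmic approximation factor~\cite{BRS94}. Its output can therefore be enumerated in space polylogarithmic in the size of the instance. Here that space is $2^{O(\kappa b)}$, since each bit of the instance can be recomputed from the sample. The approximation factor is at most $2^{O(\kappa b)}\le2^{2^h}$, so property 1 holds.
\end{proof}

\subsection{Simulating a Phase in the Low Memory MPC Model}
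A \emph{phase} performs $r$ steps of the basic process, with containers in place of independent sets.

\begin{lemma}\label{lem:phase}
Consider labelled graphs $(H,y_H,\Lambda_H)$ whose edges belong to $F$, with multipliers $a_H\in[1/n,n]$. Let $\Phi=\sum_Ha_H|y_H|^{1+\gamma/2}$. In $O(\kappa)$ rounds, adding vertices to $C$ only by legal peeling steps, one can w.h.p.\ replace each $y_H$ by weightings $y'$, its \emph{children}, such that:
\begin{enumerate}
\item $|y'|\le|y_H|$, and $4^{-r}y_H\le y'\le4^ry_H$ on the support of $y'$.
\item Of the edges of $H$ that $y_H$ covers and that do not touch $C$, all but $2^{-d/6}\Lambda_H|y_H|$ are covered by a child.
\item $\sum_{y'}|y'|^{1+\gamma/2}\le(1+2^{-r})|y_H|^{1+\gamma/2}$ for each $H$, and $\sum_Ha_H\sum_{y'}|y'|^{1+\gamma/2}\le2^{-r/101}\Phi$.
\end{enumerate}
The memory is $2^{O(\kappa b)}$ for each vertex of each $H$, plus $2^{O(\kappa b+rh)}$ for each $H$.
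\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:cont} to every $H$. We keep $y_H$ for the weighting at the start of the phase, and write $\bar y_H$ for the current one. The \emph{load} of a vertex is $w(v)=\sum_Ha_H|y_H|^{\gamma/2}\bar y_H(v)$, so initially $w(V)=\Phi$. During $r$ steps, the ratio $\bar y_H/y_H$ stays in $[4^{-r},4^r]$ outside $C$. Each step uses two kinds of fresh samples. By Hoeffding's inequality, they have the following accuracy w.h.p.
\begin{itemize}
\item Each $H$ draws $2^{O(h)}$ vertices from $y_H/|y_H|$. By averaging $1_X\bar y_H/y_H$, it estimates $\bar y_H(X)$ within $2^{-2r}|y_H|$, for $X=V$ and for every $X$ in its family of containers.
\item Each vertex $v\notin C$ draws $2^{O(r)}$ graphs $H$, with probabilities proportional to their contributions to its initial load. By averaging $\bar y_H(v)/y_H(v)$, it obtains an estimate $\hat w(v)$ within $1\%$ of $w(v)$.
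\end{itemize}

\paragraph{One step.} Call $H$ \emph{ready} if its estimate of $|\bar y_H|$ is at least $2^{-r}|y_H|$ and some container has estimated weight at least $0.96$ times this estimate. In a \emph{shifting step}, each ready $H$ takes the first such container $X$. It creates one child for each set $W_j$ of the container, namely the restriction of $\bar y_H$ to $W_j$. Then it shifts $\bar y_H$ along $X$. Since $\bar y_H(X)\ge0.95|\bar y_H|$, this at least halves $|\bar y_H|$.

The step to perform is chosen by the following rule. If $w(V)\le2^{-r/100}\Phi$, do nothing. Otherwise, perform a shifting step if it lowers $w(V)$ by at least $10\%$. If it does not, perform the peeling step of Lemma~\ref{lem:peel}(B).

We check the hypothesis of that lemma in the last case. The ready graphs carry less than $20\%$ of $w(V)$. The graphs with $|\bar y_H|<2^{1-r}|y_H|$ carry at most $2^{1-r}\Phi\le0.1\,w(V)$. Let $H$ be any other graph, and let $Z$ be a vertex cover of $F$. The set $I=V(H)\setminus Z$ is independent in $H$. So some container has $\bar y_H(I\setminus X)\le3\beta4^r|y_H|=o(|\bar y_H|)$. Since $H$ is not ready, $\bar y_H(I)\le0.97|\bar y_H|$. Hence $w(Z)\ge0.7\cdot0.03\,w(V)\ge0.02\,w(V)$, as required.

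\paragraph{The guarantees.} Each step that is not idle multiplies $w(V)$ by at most $0.991<2^{-1/100}$. So $w(V)\le2^{-r/100}\Phi$ after $r$ steps. We make the final $\bar y_H$ a child too. Property 1 is immediate, and property 2 follows by adding the losses of at most $r$ containers. The children created by shifts satisfy
\[
\sum|y'|^{1+\gamma/2}\le r\cdot3\beta\,(4^r|y_H|)^{1+\gamma/2}\le2^{-r}|y_H|^{1+\gamma/2}.
\]
Since $|\bar y_H|\le|y_H|$, the final weightings satisfy $\sum_Ha_H|\bar y_H|^{1+\gamma/2}\le w(V)$. This gives property 3.

\paragraph{Simulation.} The sampling distributions do not change during the phase, so we draw all samples in advance. Only the rule that chooses the steps needs global information. A \emph{schedule} specifies, for each step, whether to idle, to shift, or to peel with a given threshold $\tau$. There are $O(\ell)$ possible thresholds, and hence $2^{O(r\kappa)}$ schedules. We simulate all of them with the same samples.

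Draw an arc from $H$ to $H'$ if a vertex sampled by $H$ has sampled $H'$. This digraph has out-degree $2^{O(h)}$. The record of $H$ holds the data of Lemma~\ref{lem:cont}. For each vertex sampled by $H$, it also holds the initial charge and load of that vertex, its samples, and its labels and weights in $H$ and in the graphs it sampled. Under a fixed schedule, the history of a vertex is determined by these data and by the containers chosen by the graphs it sampled. The choice of $H$ in a step is determined by its earlier choices and the earlier histories of the vertices it sampled. By induction, the records within $r$ hops of $H$ determine all its choices. Exponentiation collects them in $O(\kappa)$ rounds, with memory $2^{O(\kappa b+rh)}$ per graph.

Each $H$ then broadcasts its chosen containers, for all schedules, to its vertices. The vertices compute their histories. In $O(1)$ rounds we aggregate $w(V)$ and all the sums $\hat w(\{\hat w\ge\tau\})$, for every prefix of every schedule. From these numbers, one machine reads off the schedule that follows the rule, and we keep the outcome of that schedule.
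\end{proof}

\subsection{Putting the Phases Together}\label{sec:together}
A \emph{piece} is a triple $(y,E,i)$, where $E$ is a nonempty set of edges covered by $y$, and the integer $i\ge0$ is its \emph{level}. Different pieces have disjoint edge sets. The \emph{potential} of a collection of pieces is $\Psi=\sum2^{-Ri}|y|^{1+\gamma}$. An \emph{epoch} processes all pieces in parallel as follows. Here $n_y$ is the size of the support of $y$.

\begin{enumerate}
\item \textbf{Sample.} Draw $L=n_y\lceil2^{4\sigma}\rceil$ edges from $E$, uniformly with replacement. Let $H$ be the resulting multigraph on the support of $y$, and add its edges to $F$.
\item \textbf{Bound the degrees.} Let $\Lambda$ be the least power of two with $\Lambda|y|\ge16^RL$. Call $v$ \emph{heavy} if $\deg_H(v)>\Lambda y(v)$. Output the weighting that equals $4^Ry$ on heavy vertices and $4^{-R}y$ elsewhere. It covers the edges of $H$ at heavy vertices, which we delete from $H$.
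\item \textbf{Label.} Apply Lemma~\ref{lem:label}, and output the restrictions of $y$ to the sets $W_j$.
\item \textbf{Run phases.} Run $\lceil202R/r\rceil$ phases jointly on the labelled graphs of all pieces. Children inherit the labels, and every descendant of $y$ has multiplier $2^{-Ri}|y|^{\gamma/2}$. After each phase, \emph{retire} the descendants $y'$ with $|y'|\le2^{-6R/\gamma}|y|$; they take no part in later phases. Output the retired descendants and those left at the end.
\item \textbf{Form new pieces.} Put into $C$ every vertex that is in the support of more than $2^{3\sigma}$ output weightings overall. Discard the edges that touch $C$. Assign each other edge of $E$ to the first output of its piece that covers it. This forms new pieces of level $i$. The set $E'$ of unassigned edges is \emph{promoted} to form the piece $(y,E',i+1)$.
\end{enumerate}

\begin{lemma}\label{lem:epoch}
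W.h.p., an epoch multiplies $\Psi$ by at most $2^{-R/2}$ and promotes at most a $2^{-d/8}$ fraction of the edges of each piece. It takes $\tO(M/B)$ rounds.
\end{lemma}
\begin{proof}
The round bound follows from Lemmas~\ref{lem:label} and~\ref{lem:phase}, since $R/r=\tO(M/B)$.

Fix a piece. Its heavy vertices weigh at most $2L/\Lambda\le2\cdot16^{-R}|y|$, so the output of step 2 weighs at most $3\cdot4^{-R}|y|$. The outputs of steps 2 and 3 thus have $\sum|y'|^{1+\gamma}\le4^{1-R}|y|^{1+\gamma}$. Throughout step 4, the current and the retired descendants together satisfy
\begin{equation}\label{eq:desc}
\sum|y'|^{1+\gamma/2}\le(1+2^{-r})^{\lceil202R/r\rceil}|y|^{1+\gamma/2}\le2|y|^{1+\gamma/2}.
\end{equation}
A retired descendant has $|y'|^{\gamma/2}\le8^{-R}|y|^{\gamma/2}$, so the retired ones have $\sum|y'|^{1+\gamma}\le2\cdot8^{-R}|y|^{1+\gamma}$. The quantity $\Phi$ of Lemma~\ref{lem:phase} starts at $\Psi$ and ends at most $4^{-R}\Psi$. Since $|y'|\le|y|$, it bounds the potential of the descendants left at the end. The promoted pieces have potential at most $2^{-R}\Psi$. These contributions sum to at most $2^{-R/2}\Psi$.

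Next we count the sampled edges that are promoted. Each of them is an exception to property 2 of Lemma~\ref{lem:phase} in some phase. By \eqref{eq:desc}, the descendants taking part in one phase weigh at most $2\cdot8^R|y|$ in total. Their degree parameter is at most $2^{O(R)}\Lambda$, and $\Lambda|y|\le2\cdot16^RL$. So at most $2^{O(R)-d/6}L\le2^{-d/7}L$ of the $L$ samples are promoted.

We transfer this bound to $E$ by a union bound. Each output has $1\le|y'|\le|y|\le2^M$. By the bounds above, the outputs of the piece weigh at most $3|y|^{1+\gamma}\le3\cdot2^s|y|$ in total. By \eqref{eq:inv}, their supports have total size at most $2^{3\sigma}n_y$. The set $E'$ is determined by the outputs and by the part of $C$ in the support of $y$. So it belongs to a family of $2^{O(\ell2^{3\sigma}n_y)}$ sets that is fixed before step 1. A fixed set of more than $2^{-d/8}|E|$ edges receives at most $2^{-d/7}L$ samples with probability at most $\exp(-2^{-d/8}L/8)$. As $L\ge2^{4\sigma}n_y$, w.h.p.\ this happens for no set in the family.
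\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
The algorithm makes several \emph{passes}, keeping $C$, $F$ and the charges from one pass to the next. A pass samples $\lfloor N2^k\rfloor$ of the edges that do not touch $C$, or takes all of them if there are no more than this. It then extends $C$ to cover the sample. By a union bound over the $2^N$ vertex sets, w.h.p.\ every cover of the sample touches all but a $2^{-k/2}$ fraction of these edges. So $O(\kappa)$ passes suffice.

A pass starts with one piece, which has $y\equiv1$ and holds the whole sample. It runs stages with $M=\ell,\ell/2,\ell/4,\dots$. The last stage is the first one with $M\le B$. A stage resets all levels to $0$ and runs $J=\lceil\kappa^5s/R\rceil$ epochs, with three additional rules.
\begin{itemize}
\item Except in the last stage, before each epoch the pieces with $|y|\le2^{M/2}$ are set aside for the next stage.
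\item When a piece reaches level $i^*=\lceil18k/d\rceil$, the endpoints of its edges join $C$ and the piece is dropped.
\item After $J$ epochs, every piece that was not set aside puts its vertices with $y(v)\ge1$ into $C$ and is dropped.
\end{itemize}
Thus all sampled edges touch $C$ at the end of the pass.

\paragraph{The invariant \eqref{eq:inv}.} We argue by induction over the execution. An epoch changes nonzero weights by factors of at most $2^{O(R)}$, and a pass has $O(\kappa J)$ epochs. So nonzero weights stay within $2^{\pm O(\kappa^6s)}$. If a stage starts with total weight $Y$, then it starts with $\Psi\le2^sY$. The potential never increases, even if we keep counting the pieces set aside. So the total weight of the pieces stays below $2^{Ri^*}2^sY=2^{O(\kappa^3s)}Y$. Over the $O(\kappa)$ stages, it stays below $N2^{O(\kappa^4s)}$. Inside an epoch, the total weight is larger by a factor of $O(2^s)$ at most, as in the proof of Lemma~\ref{lem:epoch}. This proves \eqref{eq:inv}.

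\paragraph{The sizes of $F$ and $C$.} By \eqref{eq:inv}, the supports of all weightings have total size at most $N2^{2\sigma}$. Hence $|F|\le N2^{O(\sigma)}$, and step 5 puts at most $N2^{-\sigma}$ vertices into $C$ per epoch.

Let $e_i$ be the number of edges that ever have level $i$ in a given stage. Lemma~\ref{lem:epoch} gives $e_{i+1}\le J2^{-d/8}e_i\le2^{-d/9}e_i$. So $e_{i^*}\le N2^{-k}$. After $J$ epochs, the pieces not set aside weigh at most $2^{-RJ/2}N2^{O(\kappa^4s)}\le N2^{-4s}$ in total. Summed over all passes and stages, these three sources add at most $N2^{-3s}$ vertices to $C$. All other vertices of $C$ come from legal peeling steps, and Lemma~\ref{lem:peel}(A) bounds their number.

\paragraph{Rounds and memory.} A stage takes $J\cdot\tO(M/B)=\tO(T)$ rounds, and there are $O(\kappa^2)$ stages in all. No object handled by a single machine is larger than $2^{O(\kappa b+rh)}=n^{o(1)}$.

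The data attached to the vertices of all pieces take $N2^{2\sigma+O(\kappa b)}\le N2^B$ words. In step 5, each of the at most $N2^{B/2}$ edges reads two lists of length at most $2^{3\sigma}$, which also fits. It remains to store $2^{O(\kappa b+rh)}$ words for each labelled graph in a phase. In the last stage $rh=O(b)$, so the first bound applies again. In any other stage, each such graph weighs at least $2^{M/2-6R/\gamma}\ge2^{M/4}$. So there are at most $N2^{\sigma-M/4}$ of them, and $rh=o(M)$. The total is again at most $N2^B$.
\end{proof}

\section{Implications on Matching and Vertex Cover}\label{sec:impl}
The additive error in Theorem~\ref{thm:sparse} depends on the number of vertices. We first bring this number close to $\mu=\mu(G)$.

\begin{lemma}\label{lem:kernel}
Let $T^3\ge\log\Delta$. In $O(T)$ rounds, with total memory $O(m+n)$, one can find an edge set $F_0$ with set of endpoints $C_0$, such that $|C_0|\le3\mu(F_0)$ and $G-C_0$ has at most $3\mu2^{T^2}$ non-isolated vertices in expectation.
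\end{lemma}
\begin{proof}
Repeat the following $T$ times. Each non-isolated vertex picks a uniformly random neighbor. For each picked vertex, add to $F_0$ the edge to one vertex that picked it. Delete the endpoints of these edges. The graph $F_0$ has maximum degree at most $2$, so $|C_0|\le3\mu(F_0)\le3\mu$.

Consider one iteration, and let $\deg$ and $\deg'$ be the degrees before and after it. Let $x_u=\sum_{v\sim u}1/\deg(v)$. Vertex $u$ is not picked with probability at most $e^{-x_u}$. So
\[
\E\sum_{v:\deg(v)>0}\frac{\deg'(v)}{\deg(v)}\le\sum_ux_ue^{-x_u}\le\sum_u(1-e^{-x_u})\le\E[\text{number of picked vertices}].
\]
Over all iterations, the right side sums to at most $3\mu$. A vertex that is still non-isolated at the end has $\deg'(v)/\deg(v)\ge\Delta^{-1/T}\ge2^{-T^2}$ in some iteration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T=\lceil\kappa^{12}\log^{1/3}\Delta\rceil$ for (a) and $T=\lceil\ell^{2/5}\rceil$ for (b), and let $s=T^2$. Apply Lemma~\ref{lem:kernel}. Let $G'$ be $G-C_0$ without its isolated vertices, with $N$ vertices and $m'$ edges. With probability $1-o(1)$, we have $N\le4^s\mu$. If $G'$ is empty, take $F=C=\emptyset$ below.

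For (a), let $B=\ell/\kappa$. Then \eqref{eq:cond} holds and $2\kappa k\ge\log\Delta$. So Theorem~\ref{thm:sparse} applies to $G'$ and gives $F$ and $C$ within the claimed memory.

For (b), let $B=\min\{\ell/\kappa,\log(m'/N)\}$, so that $N2^B\le m$ and $m'\le N2^{\kappa B}$. Suppose that $B\ge\kappa^{10}T^2$. Then $\lambda\le\ell^{1/5}/\kappa^{10}$, so \eqref{eq:cond} holds. Also $T^3/\lambda^2\ge B^2/\ell^{4/5}\ge B$, so $k=B/2$, and Theorem~\ref{thm:sparse} applies. If instead $B<\kappa^{10}T^2$, then $G'$ is already sparse, and we take $F=E(G')$.

\paragraph{A constant approximation.} In all cases $|F|\le N2^{O(\kappa^{10}s)}$. Deleting the $\lfloor N2^{-3s}\rfloor$ vertices of largest degree in $F$ leaves maximum degree $2^{O(\kappa^{10}s)}$. We run the maximal matching algorithm of~\cite{GU19} on the union of this graph and $F_0$. It takes $\tO(\sqrt s)=\tO(T)$ rounds and returns a matching $\mathcal{M}$. Since $F_0$ and $F$ are vertex-disjoint,
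\[
\vc(F_0)+\vc(F)\le2|\mathcal{M}|+N2^{-3s}.
\]
In the already sparse case, let $C$ consist of the deleted and the matched vertices of $G'$. In every case, $C_0\cup C$ is a vertex cover of $G$, and
\[
\mu\le|C_0\cup C|\le1000|\mathcal{M}|+501N2^{-3s}\le1000|\mathcal{M}|+\mu/2 .
\]
So the cover is at most $2000$ times as large as the matching. This can be checked in $O(1)$ rounds. We run $O(\log n)$ independent copies in parallel, abort any copy that exceeds its memory, and keep one that passes the check. This succeeds w.h.p.

\paragraph{A $(2+\eps)$-approximation of minimum vertex cover.} Deleting the endpoints of $\mathcal{M}$ lowers the maximum matching size by at least $|\mathcal{M}|\ge\mu/2000$. After $O(\log(2/\eps))$ repetitions, the remaining graph has maximum matching size at most $\eps\mu/2000$. One more call covers it with at most $\eps\mu$ vertices. The matchings of the earlier calls form a single matching of $G$. Adding its endpoints gives a cover of size at most $(2+\eps)\mu\le(2+\eps)\vc(G)$.

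\paragraph{A $(1+\eps)$-approximation of maximum matching.} Fischer, Mitrovi\'c and Uitto~\cite[Theorems 1.2 and 6.1]{FMU22} reduce this problem to $\poly(1/\eps)$ calls to any constant-approximate matching algorithm and $\poly(1/\eps)$ operations on disjoint components of size $\poly(1/\eps)$. For constant $\eps$, each such operation takes $O(1)$ rounds, and the calls are on graphs of size $O(m+n)$ and maximum degree $O(\Delta)$. The bounds in (a) and (b) therefore change only by constant factors.
\end{proof}

\appendix
\section{Missing Proofs}\label{app}
\subsection{Proof of Lemma~\ref{lem:round}}
We repeatedly subtract heavy-tailed components from the vectors. The edges whose inner product changes noticeably are captured by level sets of these components. The labels imply that few other edges have a large inner product.

\paragraph{The process.} Let $q^*$ be the power of two in $[40b/h,80b/h)$, and let $a=32\log(1/\rho)/\gamma$. For $q\in\{2,4,8,\dots,q^*\}$, put $\delta_q=q^a2^{-h/2}$. We have $\log q^*\le\kappa$ and $a\kappa=O(rt)\ll h$. We also have $q^*\log(1/\rho)=O(rb/h)\ll d$. Therefore
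\begin{equation}\label{eq:q}
\delta_{q^*}\le2^{-h/4}\qquad\text{and}\qquad\rho^{2q^*}\ge2^{-d/4}.
\end{equation}
Start with $g_v=f_v$, and define $N_q=\max_{\|\xi\|=1}(\E_v\ip{g_v}{\xi}^q)^{1/q}$. While $N_q>\delta_q$ for some $q$, take the smallest such $q$ and a maximizing $\xi$. Put $\psi(v)=\ip{g_v}{\xi}$, and update
\[
g_v\leftarrow g_v-\psi(v)^{q-1}\xi\qquad\text{for all }v.
\]
Since $|\psi|\le1$, the update lowers $\|g_v\|^2$ by $2\psi(v)^q-\psi(v)^{2q-2}\ge\psi(v)^q$. Writing $\psi_j$ and $q_j$ for the choices in step $j$, we get
\begin{equation}\label{eq:budget}
\sum_j\psi_j(v)^{q_j}\le1\qquad\text{for every }v.
\end{equation}
Each step has $\E\psi^q>\delta_q^q\ge2^{-40b}$, so there are at most $2^{40b}$ steps.

The value $N_2$ never increases. Indeed, the optimality of $\xi$ gives $\E_v[\psi(v)^{q-1}g_v]=(\E\psi^q)\,\xi$. So for every vector $\xi'$, the update replaces the function $\chi(v)=\ip{g_v}{\xi'}$ by $\chi-\psi^{q-1}\ip{\psi^{q-1}}{\chi}/\E\psi^q$. This map is a contraction, because $\|\psi^{q-1}\|^2\le\E\psi^q$. Hence $N_2\le2^{-h/2}\le\delta_2$ throughout, and every step has $q\ge4$. By the minimality of $q$, we have $N_{q/2}\le\delta_{q/2}=2^{-a}\delta_q$, and so
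\begin{equation}\label{eq:steep}
\E|\psi|^{q/2}\le2^{-aq/2}(\E\psi^q)^{1/2}.
\end{equation}

\paragraph{Few edges stay correlated.} For the final vectors, let $\Gamma(u,v)=\ip{g_u}{g_v}^{q^*}\in[0,1]$. This is the Gram kernel of their tensor powers. So it defines a positive semidefinite operator with $\tr\Gamma\le1$. By \eqref{eq:q},
\[
\|\Gamma\|_\HS^2\le\E_{u,v}\Gamma(u,v)\le\delta_{q^*}^{q^*}\le2^{-10b}.
\]
The projection $\Pi$ has rank at most $2^{8b}$, so
\[
\frac{2}{\Lambda|y|}\sum_{uv\in E(H)}\Gamma(u,v)=\tr(A\Gamma)\le\|\Pi A\|_\HS\|\Gamma\|_\HS+\|(\Id-\Pi)A\|\tr\Gamma\le2^{-b}+2^{-d}.
\]
Thus the edges with $|\ip{g_u}{g_v}|\ge\rho/2$ have mass at most $(2/\rho)^{q^*}2^{1-d}\le2^{-d/2}$. It remains to capture every edge whose inner product has changed by at least $\rho/2$.

\paragraph{The sets.} For each step $j$ and each power of two $x\in[2^{-42b},1]$, take a set with
\[
\{\psi_j^{q_j}\ge x\}\subseteq W_{j,x}\subseteq\{\psi_j^{q_j}\ge x/2\}.
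\]
A circuit of size $2^{O(b)}$ computes such sets from $f_v$, by replaying the process with the vectors $\xi$ built in. Each update is $O(q^*)$-Lipschitz near the unit ball and there are at most $2^{40b}$ updates, so $2^{O(b)}$ digits of precision suffice. We select each $W_{j,x}$ independently with probability $\min\{1,x\rho^{-3q_j}\}$.

\paragraph{The changed edges are captured.} Suppose that $\ip{g_u}{g_v}$ has changed by at least $\rho/2$. Let $\psi_j^+$ and $\psi_j^-$ be the larger and the smaller of $|\psi_j(u)|$ and $|\psi_j(v)|$. Step $j$ changes the inner product by at most $3(\psi_j^+)^{q_j-1}\psi_j^-$. For some $q$, the steps with $q_j=q$ account for a change of at least $\rho/(2\kappa)$. Summing over these steps, H\"older's inequality and \eqref{eq:budget} give
\[
\frac{\rho}{2\kappa}\le3\Big(\sum_j(\psi_j^+)^q\Big)^{1-1/q}\Big(\sum_j(\psi_j^-)^q\Big)^{1/q}\le6\Big(\sum_j(\psi_j^-)^q\Big)^{1/q}.
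\]
Hence $\sum_j(\psi_j^-)^q\ge\rho^{2q}$. Terms below $2^{1-42b}$ contribute at most $2^{-b}\le\rho^{2q}/2$. For each other term, both $u$ and $v$ lie in a set $W_{j,x}$ with $x\ge(\psi_j^-)^q/2$. The values $x\rho^{-3q}$ of these sets sum to at least $\rho^{-q}/4\ge\ell^2$. So w.h.p.\ every such edge is inside a selected set.

\paragraph{The selected sets are cheap.} Fix a step $j$. Write $q=q_j$, $e_j=\E\psi_j^q$ and $\zeta=2^{-aq/2}$. The values $x\le2\zeta e_j$ sum to at most $4\zeta e_j$. For larger $x$, Markov's inequality and \eqref{eq:steep} give $\pi(W_{j,x})\le\sqrt\zeta$. Moreover, $\sum_xx\,\pi(W_{j,x})\le4e_j$. Therefore
\[
\sum_xx\,\pi(W_{j,x})^{1+\gamma/2}\le4\zeta e_j+4\zeta^{\gamma/4}e_j\le8\rho^{4q}e_j,
\]
where we used $\zeta^{\gamma/4}=\rho^{4q}$. By \eqref{eq:budget}, $\sum_je_j\le1$. So the expectation of $\sum\pi(W)^{1+\gamma/2}$ over the selected sets is at most $8\rho^4\le\beta/2$. With positive probability, this sum is at most $\beta$ and all changed edges are captured. We fix such a selection. \qed

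\end{document}
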